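\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\OO{\mathcal{O}}
\newcommand\FF{\mathcal{F}}
\newcommand\id{\mathrm{id}}
\newcommand\wt{\mathrm{wt}}

\title{$k$-Schur Positivity in $K$-theory and the Two Peterson Isomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The homology and the $K$-homology of the affine Grassmannian of $SL_n(\CC)$ are realized by the same ring of symmetric functions, which therefore has two Schubert bases. Lam, Schilling, and Shimozono conjectured that the $K$-theoretic basis expands nonnegatively in the homological one. We prove this conjecture, extend it to all torus-equivariant Schubert classes of the affine flag variety, and give a cancellation-free rule for the coefficients. It follows that the $K$-theoretic $k$-Schur functions are Schur positive, as are the numerators of the images of quantum Grothendieck polynomials under the isomorphism of Ikeda, Iwao, and Maeno. We also obtain a birational isomorphism from the quantum $K$-theory of the flag variety to its quantum cohomology that is subtraction-free in the Schubert bases.
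\end{abstract}

\section{Introduction}

Let $n=k+1\geq 2$, let $Fl_n$ be the variety of complete flags in $\CC^n$, and let $Gr$ be the affine Grassmannian of $SL_n(\CC)$. After localization, the Peterson isomorphism \cite{LS} identifies the quantum cohomology $QH^*(Fl_n)$ with $H_*(Gr)$. Ikeda, Iwao, and Maeno \cite{IIM} solved the relativistic Toda lattice to obtain an analogous map $\Phi_n$ from $QK(Fl_n)$ to $K_*(Gr)$. The two targets are the same ring $\Lambda_{(n)}=\ZZ[h_1,\dots,h_{n-1}]$, where $h_r$ is the complete symmetric function. Thus the whole difference between quantum cohomology and quantum $K$-theory is contained in the transition matrix between two bases of $\Lambda_{(n)}$.

The main result of this paper is that this matrix is nonnegative. We also determine its entries.

\subsection{$k$-Schur functions and their $K$-theoretic analogues}

The Schubert varieties of $Gr$ are indexed by the set $\mathcal B_k$ of partitions with parts at most $k$. We write $\mu\leq\lambda$ for their inclusion order. Lam \cite{Lam} proved that their fundamental classes are the {\it $k$-Schur functions\/} $s^{(k)}_\lambda$. Lam, Schilling, and Shimozono \cite{LSS} identified the Schubert basis of $K_*(Gr)$, given by the ideal sheaves of the boundaries of the Schubert varieties, with the {\it $K$-theoretic $k$-Schur functions\/} $g^{(k)}_\lambda$.

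Let $\sigma$ be the automorphism of $\Lambda_{(n)}$ given by $\sigma(h_r)=1+h_1+\dots+h_r$, and put
\[
\tilde g^{(k)}_\lambda=\sigma^{-1}\Bigl(\sum_{\mu\leq\lambda}g^{(k)}_\mu\Bigr).
\]
Ikeda, Iwao, and Naito \cite{IIN} showed that these are the closed $k$-Schur Katalan functions of \cite{BMS}, and that they give the numerators of the images of the quantum Grothendieck polynomials under $\Phi_n$.

\begin{theorem}\label{thm:Gr}
For every $\lambda\in\mathcal B_k$, both $g^{(k)}_\lambda$ and $\tilde g^{(k)}_\lambda$ are nonnegative integer combinations of the $k$-Schur functions $s^{(k)}_\mu$ with $\mu\leq\lambda$.
\end{theorem}

The assertion on $g^{(k)}_\lambda$ is \cite[Conjecture 7.20(1)]{LSS}, which to our knowledge has remained open. Since $k$-Schur functions are Schur positive (see \cite{BMPS}), so are $g^{(k)}_\lambda$ and $\tilde g^{(k)}_\lambda$. By duality, every affine Schur function is a nonnegative, possibly infinite, sum of affine stable Grothendieck polynomials.

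\subsection{The affine flag variety}

Let $\FF$ be the affine flag variety of $SL_n(\CC)$. Its Schubert varieties $X_w$ are indexed by the affine symmetric group $W$. Let $T$ be the diagonal torus of $GL_n(\CC)$, with characters $Y_1,\dots,Y_n$. In $K^T_*(\FF)$ we have the classes
\[
\OO_w=[\OO_{X_w}],\qquad \xi_w=[\OO_{X_w}(-\partial X_w)].
\]
We regard $H_T^*(\mathrm{pt})$ as the subring $\ZZ[Y_1,\dots,Y_n]$ of the representation ring $R=\ZZ[Y_1^{\pm1},\dots,Y_n^{\pm1}]$ through
\begin{equation}\label{eq:subst}
Y_a=1+c_1^T(Y_a)\qquad(1\leq a\leq n).
\end{equation}
Localization at the $T$-fixed points then places $K^T_*(\FF)$ and $H^T_*(\FF)$ in one vector space (\S\ref{ssec:loc}), where their Schubert bases can be compared.

\begin{theorem}\label{thm:main}
For every $w\in W$ we have
\begin{equation}\label{eq:main}
\xi_w=\sum_{v\leq w}c_{w,v}\,[X_v],
\end{equation}
where $c_{w,v}$ is a polynomial in $Y_1,\dots,Y_n$ with nonnegative integer coefficients, and $c_{w,w}$ is a monomial.
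\end{theorem}

Theorem \ref{thm:rule} writes $c_{w,v}$ as a sum of monomials over explicit walks in the Bruhat order. At $Y_1=\dots=Y_n=1$ it gives a counting rule for all coefficients in Theorem \ref{thm:Gr}.

\subsection{Quantum $K$-theory and quantum cohomology}

Let $W^0$ be the set of minimal representatives of $W/S_n$. Write its elements as $ut_\beta$, with $u\in S_n$ and $\beta$ in the coroot lattice. Let $S^u$ and $\OO^u$ be the Schubert classes of $QH^*(Fl_n)$ and $QK(Fl_n)$. By \cite{LS} and \cite{Kato} (see also \cite{LLMiS,CL}), there are injective ring homomorphisms
\begin{align*}
H_*(Gr)&\to QH^*(Fl_n)[q^{-1}],& [X_{ut_\beta}]&\mapsto q^\beta S^u,\\
K_*(Gr)&\to QK(Fl_n)[Q^{-1}],& \OO_{ut_\beta}&\mapsto Q^\beta\OO^u,
\end{align*}
which induce isomorphisms of fraction fields. Here $QK(Fl_n)$ means the $\ZZ[Q]$-span of the Schubert classes.

\begin{corollary}\label{cor:quantum}
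There is an isomorphism from the fraction field of $QK(Fl_n)$ to that of $QH^*(Fl_n)$ such that, for $ut_\beta\in W^0$,
\[
Q^\beta\OO^u\longmapsto\sum_{vt_\gamma\in W^0,\ vt_\gamma\leq ut_\beta}d_{v,\gamma}\,q^\gamma S^v
\]
with positive integers $d_{v,\gamma}$. In particular, each $Q_i$ and each $\OO^u$ is sent to a quotient of two Schubert positive classes.
\end{corollary}

\subsection{Method of proof and earlier work}

For large $k$, the assertion on $g^{(k)}_\lambda$ in Theorem \ref{thm:Gr} is the Schur positivity of dual stable Grothendieck polynomials \cite{Len,LP}. For $w\in S_n$, Theorem \ref{thm:main} is dual to the positive expansion of Schubert polynomials in Grothendieck polynomials, conjectured by Lenart and proved by Lascoux \cite{Las}; see also \cite{Wei}. The substitution \eqref{eq:subst} is implicit in the divided difference calculus of Lascoux and Sch\"utzenberger. On the permutohedral variety it gives the exceptional isomorphism of Berget, Eur, Spink, and Tseng \cite{BEST}.

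Under \eqref{eq:subst}, a Demazure operator of $K$-theory differs from that of homology by a ratio of two determinant line bundles. We show that every affine permutation has a reduced word along which all the denominators cancel. Each remaining numerator acts on homology as the total Segre class of a subbundle of a trivial bundle. We prove that this action is positive by cutting the total space of the subbundle with coordinate hyperplanes. The resulting formula is an equivariant refinement of the Pieri rule conjectured in \cite{LLMS} and proved by Lee \cite{Lee}. We use Lee's theorem to make the rule exact, but not in the proofs of Theorems \ref{thm:Gr} and \ref{thm:main}.

\subsection{Further discussions}

The signs of the structure constants of quantum $K$-theory are the subject of the recent preprints \cite{P1,P2}, and Hodges and Yin \cite{HY} have given a positive rule for the structure constants of $H^*(Fl_n)$. We do not obtain a positive rule for the structure constants of $QK(Fl_n)$. Our results express them through Gromov--Witten invariants, but the expression involves the inverse of the matrix $(c_{w,v})$, which has negative entries. Nor do we treat the conjectures of \cite{BMS} on Katalan functions of arbitrary root ideals. For groups other than $SL_n$ we prove only a weaker comparison, with rational coefficients and a twist (Proposition \ref{prop:G}).

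\subsection{Organization}

In Section 2 we construct the comparison between $K$-homology and homology. Section 3 contains the proof of Theorem \ref{thm:main}. In Section 4 we deduce Theorem \ref{thm:Gr} and Corollary \ref{cor:quantum}. Section 5 gives the combinatorial rule and examples, and Section 6 concerns other groups.

\section{Construction of the Comparison Isomorphism}

\subsection{Affine flags}

Extend the standard basis of $\CC(\!(t)\!)^n$ to vectors $\mathbf e_a$ $(a\in\ZZ)$ by $\mathbf e_{a-n}=t\,\mathbf e_a$. Then $T$ acts on $\mathbf e_a$ by $Y_a$, where $Y_{a+n}=Y_a$. Let $V_i$ be the $\CC[[t]]$-span of the $\mathbf e_a$ with $a\leq i$. A point of $\FF$ is a chain of lattices $L=(L_i)_{i\in\ZZ}$ such that
\[
L_{i-1}\subset L_i,\qquad L_{i-n}=tL_i,\qquad \dim L_i/V_{i-M}=M\quad(M\gg0).
\]
The projection $\pi:\FF\to Gr$ sends $L$ to $L_0$.

The group $W$ consists of the bijections $w$ of $\ZZ$ with $w(a+n)=w(a)+n$ and $\sum_{a=1}^n(w(a)-a)=0$. For $a\not\equiv b\pmod n$, the reflection $t_{ab}$ exchanges $a+jn$ and $b+jn$ for all $j$. The simple reflections are $s_i=t_{i,i+1}$ $(i\in\ZZ/n\ZZ)$. Put
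\[
J_i(w)=\{w(a)\mid a\leq i\}.
\]
The $T$-fixed point $w$ of $\FF$ is the chain whose $i$th lattice is spanned by the $\mathbf e_a$ with $a\in J_i(w)$. Its orbit under the Iwahori group $I$, the stabilizer of $(V_i)$, is the cell $X_w^\circ$. This cell has dimension $\ell(w)$ and closure $X_w$.

\subsection{Localization}\label{ssec:loc}

Let $\mathcal M$ be the vector space over $\QQ(Y_1,\dots,Y_n)$ with basis $\iota_w$ $(w\in W)$. By the localization theorem and \eqref{eq:subst}, both $K^T_*(\FF)$ and $H^T_*(\FF)$ embed in $\mathcal M$, with $\iota_w$ the class of the fixed point $w$. Define linear operators on $\mathcal M$ by
\begin{equation}\label{eq:AD}
A_i\,\iota_w=\frac{\iota_w-\iota_{ws_i}}{Y_{w(i+1)}-Y_{w(i)}},\qquad
D_i\,\iota_w=\frac{Y_{w(i+1)}\,\iota_w-Y_{w(i)}\,\iota_{ws_i}}{Y_{w(i+1)}-Y_{w(i)}}.
\end{equation}
The projective line obtained by varying $L_i$ has tangent character $Y_{w(i+1)}/Y_{w(i)}$ at $w$, and \eqref{eq:AD} gives its class in homology and in $K$-homology. So $A_i$ and $D_i$ are the usual push-pull operators.

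We use the following standard facts \cite{KK,Kum}. First,
\begin{equation}\label{eq:A}
A_i[X_v]=\begin{cases}[X_{vs_i}]&\text{if }vs_i>v,\\0&\text{otherwise.}\end{cases}
\end{equation}
Second, for any reduced expression $w=s_{i_1}\cdots s_{i_\ell}$,
\begin{equation}\label{eq:words}
\OO_w=D_{i_\ell}\cdots D_{i_1}\,\iota_\id=\sum_{v\leq w}\xi_v,\qquad
\xi_w=(D_{i_\ell}-1)\cdots(D_{i_1}-1)\,\iota_\id .
\end{equation}

\subsection{Determinant operators}

For a set $J\subset\ZZ$ that differs from $\ZZ_{\leq i}$ in finitely many elements, put
\[
\wt_i(J)=\prod_{a\leq i,\ a\notin J}Y_a\ \prod_{a>i,\ a\in J}Y_a^{-1}.
\]
Define commuting invertible operators on $\mathcal M$ by
\[
z_i\,\iota_w=Y_{w(i)}\,\iota_w,\qquad \delta_i\,\iota_w=\wt_i(J_i(w))\,\iota_w .
\]
They depend only on $i$ modulo $n$. In $K$-theory they are the tensor products with $L_i/L_{i-1}$ and with $\det V_i/\det L_i$.

\begin{lemma}\label{lem:ops}
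We have the following.

(1) $D_i-1=A_iz_i$ and $D_i=z_{i+1}A_i$.

(2) $z_i=Y_i\,\delta_{i-1}\delta_i^{-1}$.

(3) $\delta_j\,\iota_\id=\iota_\id$, and $\delta_jA_i=A_i\delta_j$ if $j\not\equiv i\pmod n$.
\end{lemma}

\begin{proof}
(1) is read off from \eqref{eq:AD}. (2) follows from $J_i(w)=J_{i-1}(w)\sqcup\{w(i)\}$. (3) holds because $J_j(\id)=\ZZ_{\leq j}$, and $J_j(ws_i)=J_j(w)$ for $j\not\equiv i$.
\end{proof}

\begin{proposition}\label{prop:iso}
The expansion \eqref{eq:main} holds with $c_{w,v}\in\ZZ[Y_1,\dots,Y_n]$, and $c_{w,w}$ is a monomial. Hence $K^T_*(\FF)=R\cdot H^T_*(\FF)$ in $\mathcal M$.
\end{proposition}

\begin{proof}
By \eqref{eq:subst}, $z_i$ is also the cap product with $1+c_1^T(L_i/L_{i-1})$, so it preserves $H_*^T(\FF)$. Thus $\xi_w\in H^T_*(\FF)$ by \eqref{eq:words} and Lemma \ref{lem:ops} (1). Both $\xi_w$ and $[X_w]=A_{i_\ell}\cdots A_{i_1}\iota_\id$ are combinations of the $\iota_v$ with $v\leq w$. Since the word is reduced, their coefficients of $\iota_w$ are nonzero, and the ratio of these coefficients is $\prod_{r=1}^{\ell} Y_{s_{i_1}\cdots s_{i_{r-1}}(i_r)}$. This gives the triangularity, and $c_{w,w}$ is a unit of $R$.
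\end{proof}

Setting all $Y_a=1$ forgets the torus action in both theories. We thus obtain an isomorphism of abelian groups
\[
\theta:K_*(\FF)\overset{\sim}{\longrightarrow}H_*(\FF),\qquad
\xi_w\mapsto\sum_{v\leq w}c_{w,v}(1,\dots,1)\,[X_v].
\]

\section{Proof of Theorem \ref{thm:main}}

We call an element of $\mathcal M$ {\it positive\/} if it is a combination of the $[X_v]$ whose coefficients are Laurent polynomials in $Y_1,\dots,Y_n$ with nonnegative integer coefficients. By \eqref{eq:A}, $A_i$ preserves positivity. We will see that $\delta_i$ does too, whereas $\delta_i^{-1}$ does not. So the first task is to remove the inverses that come from Lemma \ref{lem:ops} (2).

\subsection{Admissible words}

\begin{definition}
A word with letters in $\ZZ/n\ZZ$ is {\rm admissible} if, for every $i$, the letter $i+1$ occurs between any two occurrences of $i$.
\end{definition}

For example, when $n\geq3$ the word $(1,2,1)$ is admissible and $(2,1,2)$ is not.

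\begin{lemma}\label{lem:word}
Every $w\in W$ has an admissible reduced word.
\end{lemma}

\begin{proof}
Call the value $w(a)$ a {\it record\/} of $w$ if $w(b)<w(a)$ for all $b<a$. Records exist, for example $\max J_0(w)$. If $w(a)$ is a record and $w(a)<w(a+1)$, then $w(a+1)$ is a record. Hence, if no record is immediately followed by a smaller value, then $w$ is increasing from some point on, and $w=\id$ by periodicity.

If $w\neq\id$, choose $i$ such that $w(i)$ is a record and $w(i)>w(i+1)$, and replace $w$ by $ws_i$. Repeat until the identity is reached. The letters used, read backwards, form a reduced word of the original element. No step moves a value to the left of a smaller one. Therefore a value that is a record at some stage is a record at all later stages.

Suppose that the letter $i$ is used twice, with neither $i$ nor $i+1$ used in between. After the first use, position $i+1$ holds a record. Only $s_i$ and $s_{i+1}$ change that position, so it holds the same record just before the second use. Then there is no descent at $i$, which is a contradiction.
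\end{proof}

\subsection{A factorization of the Schubert classes}

Fix a reduced word $(i_1,\dots,i_\ell)$ of $w$. For $1\leq r\leq\ell$, let $r^+$ be the least $p>r$ with $i_p=i_r$, and let $r^+=\ell+1$ if there is none. Define
\begin{align*}
e_r&=\#\{p\mid r<p<r^+,\ i_p=i_r+1\}-\begin{cases}1&\text{if }r^+\leq\ell,\\0&\text{otherwise,}\end{cases}\\
f_r&=1-\#\{p\mid r<p<r^+,\ i_p=i_r-1\}.
\end{align*}

\begin{proposition}\label{prop:factor}
We have
\begin{align}
\xi_w&=Y_{i_1}\cdots Y_{i_\ell}\;\delta_{i_\ell}^{e_\ell}A_{i_\ell}\cdots\delta_{i_1}^{e_1}A_{i_1}\,\iota_\id,\label{eq:xi}\\
\OO_w&=Y_{i_1+1}\cdots Y_{i_\ell+1}\;\delta_{i_\ell}^{f_\ell}A_{i_\ell}\cdots\delta_{i_1}^{f_1}A_{i_1}\,\iota_\id.\label{eq:O}
\end{align}
If the word is admissible, then $e_r\geq0$ and $f_r\in\{0,1\}$ for all $r$, and $f_\ell=1$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ops} (1) and (2),
\[
D_i-1=Y_i\,A_i\,\delta_{i-1}\delta_i^{-1},\qquad D_i=Y_{i+1}\,\delta_i\delta_{i+1}^{-1}A_i .
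\]
Insert these in \eqref{eq:words}. Using Lemma \ref{lem:ops} (3), move each factor $\delta_j^{\pm1}$ to the right until it meets an $A_j$ or is absorbed by $\iota_\id$.

Consider the operator $A_j$ in position $r$, so $j=i_r$. In the product for $\xi_w$ it collects one $\delta_j$ from each letter $j+1$ between $r$ and $r^+$, and one $\delta_j^{-1}$ from position $r^+$ if $r^+\leq\ell$. In the product for $\OO_w$ it collects one $\delta_j$ from position $r$ itself, and one $\delta_j^{-1}$ from each letter $j-1$ between $r$ and $r^+$. This proves both formulas.

Let the word be admissible. Then $e_r\geq0$ by definition. Two letters $j-1$ between $r$ and $r^+$ would have a letter $j$ between them, contrary to the choice of $r^+$. Hence $f_r\in\{0,1\}$. Finally $f_\ell=1$, since no letter follows position $\ell$.
\end{proof}

\subsection{Strong strips}

We write $v\lessdot w$ for a cover in the Bruhat order. Then $w=vt_{ab}$ with $a<b$ and $v(a)<v(b)$, and no $c$ satisfies both $a<c<b$ and $v(a)<v(c)<v(b)$ \cite[\S8.3]{BB}. Taking $c=a+n$, we see that
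\begin{equation}\label{eq:cover}
b-a<n\quad\text{or}\quad v(b)-v(a)<n .
\end{equation}

Fix $i\in\ZZ$. The following notions are from \cite{LLMS}. A {\it marked $i$-cover\/} is a cover $v\lessdot w$ together with a pair $(a,b)$ such that $w=vt_{ab}$ and $a\leq i<b$. Its {\it mark\/} is $v(b)=w(a)$, and it is determined by $v$, $w$, and the mark. A {\it strong $i$-strip\/} $S$ with top $w$ and bottom $v$ is a chain of marked $i$-covers
\[
v=u_0\lessdot u_1\lessdot\dots\lessdot u_r=w\qquad(r\geq0)
\]
whose marks satisfy $m_1<\dots<m_r$.

We attach a weight to $S$. For $m\in\ZZ$ let $u^{(m)}=u_j$, where $j$ is the number of marks that are at most $m$, and put
\[
J(S)=\{m\in\ZZ\mid m\in J_i(u^{(m)})\},\qquad \wt(S)=\wt_i(J(S)).
\]
Replacing $i$ by $i+n$ translates the marks by $n$ and preserves the weights.

\subsection{Positivity of $\delta_i$}

\begin{proposition}\label{prop:delta}
For $w\in W$ we have
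\begin{equation}\label{eq:delta}
\delta_i[X_w]=\sum_S\wt(S)\,[X_{v(S)}]+E,
\end{equation}
where $S$ runs over the strong $i$-strips with top $w$, $v(S)$ is the bottom of $S$, and $E$ is positive. In particular, $\delta_i$ preserves positivity.
\end{proposition}

We will show in Section 5 that $E=0$.

\begin{proof}
Choose $M$ such that $V_{i-M}\subset L_i\subset V_{i+M}$ for all $L\in X_w$. Let $U=V_{i+M}/V_{i-M}$, with coordinates $x_m$ dual to the vectors $\mathbf e_m$. For $u\leq w$ and $i-M\leq m\leq i+M$, the set
\[
\{(L,x)\in X_u^\circ\times U\mid x\in(L_i\cap V_m)/V_{i-M}\}
\]
is a vector bundle over $X_u^\circ$ of rank
\[
r_m(u)=\#\{p\in J_i(u)\mid i-M<p\leq m\}.
\]
Let $P_m(u)$ be its closure in $X_w\times U$. It is an irreducible $I$-stable variety of dimension $\ell(u)+r_m(u)$. Note that $P_{i-M}(u)=X_u\times\{0\}$, and that $P_{i+M}(w)$ is the total space of the bundle $L_i/V_{i-M}$ over $X_w$.

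Let $\CC^*$ act on $U$ by scaling, with equivariant parameter $\hbar$. We work in the localized $T\times\CC^*$-equivariant Borel--Moore homology of $X_w\times U$ (see \cite{Bri}), which has the fixed points $(u,0)$ as a basis. The weight of $\mathbf e_m$ is $\hbar+c_1^T(Y_m)$. The only denominators that occur are these weights and the roots, so we may set $\hbar=1$ and regard all classes as elements of $\mathcal M$. The weight of $\mathbf e_m$ then becomes $Y_m$. The class of the total space of a bundle is the class of its base divided by its Euler class. Hence
\begin{equation}\label{eq:top}
\delta_i[X_w]=Y_{i-M+1}\cdots Y_i\;[P_{i+M}(w)].
\end{equation}

{\it Step 1: a dimension bound.} Let $v\lessdot u=vt_{ab}$ with $a<b$. The difference $r_m(v)-r_m(u)$ is the number of integers $j$ such that
\[
a+jn\leq i<b+jn\quad\text{and}\quad v(a)+jn\leq m<v(b)+jn .
\]
By \eqref{eq:cover} there is at most one such $j$. Passing along a saturated chain, we get
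\begin{equation}\label{eq:dim}
\dim P_m(v)\leq\dim P_m(u)\qquad(v\leq u).
\end{equation}

{\it Step 2: a hyperplane section.} Let $m>i-M$. If $m\notin J_i(u)$, then $P_m(u)=P_{m-1}(u)$. If $m\in J_i(u)$, then $x_m$ is not identically zero on $P_m(u)$. Its zero locus has pure dimension $\dim P_m(u)-1=\dim P_{m-1}(u)$, and it is contained in the union of the $P_{m-1}(v)$ with $v\leq u$. By \eqref{eq:dim}, each of its components is one of these varieties. Therefore
\begin{equation}\label{eq:cut}
Y_m\,[P_m(u)]=\sum_{v\leq u}\mu_v\,[P_{m-1}(v)]\qquad(m\in J_i(u))
\end{equation}
with integers $\mu_v\geq0$, and clearly $\mu_u\geq1$.

{\it Step 3: marked covers occur.} Let $v\lessdot u=vt_{ab}$ be a marked $i$-cover with mark $m=v(b)$. Then $m=u(a)\in J_i(u)$. We claim that $\mu_v\geq1$. By Step 1 we have $r_{m-1}(v)=r_{m-1}(u)+1$, so $P_{m-1}(v)$ has the dimension of the zero locus. It remains to show that $P_{m-1}(v)\subset P_m(u)$.

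Let $N$ be the $\CC(\!(t)\!)$-linear map that sends $\mathbf e_{v(a)+jn}$ to $\mathbf e_{m+jn}$ for all $j$ and kills the other $\mathbf e_p$. Let $L(\epsilon)$ be the image of the fixed point $v$ under $1+\epsilon N$. This parametrizes the $T$-stable curve joining $v$ to $u$, so $L(\epsilon)\in X_u^\circ$ for $\epsilon\neq0$.

Take $p\in J_i(v)$ with $p<m$. Then $(1+\epsilon N)\mathbf e_p$ lies in $L(\epsilon)_i$. It also lies in $V_m$, unless $p=v(a)+jn$ with $j\geq1$. In that case $m-v(a)>n$, so $b-a<n$ by \eqref{eq:cover}. Then $a+jn>b>i$, which contradicts $p\in J_i(v)$. Letting $\epsilon\to0$, we find that $P_m(u)$ contains the whole fiber of $P_{m-1}(v)$ over the fixed point $v$. Since $P_m(u)$ is closed and $I$-stable, the claim follows.

{\it Step 4: iteration.} Starting from $P_{i+M}(w)$, apply Step 2 for $m=i+M,\dots,i-M+1$. This writes $[P_{i+M}(w)]$ as a sum of classes $[X_v]$ multiplied by Laurent monomials. By Step 3, each strong $i$-strip $S$ with top $w$ accounts for one of the terms, namely the one that passes through the varieties $P_m(u^{(m)})$. Distinct strips give distinct terms. The coefficient of this term is the product of the $Y_m^{-1}$ over all $m\in J(S)$ with $m>i-M$. Multiplying it by the monomial in \eqref{eq:top} gives $\wt(S)$. The remaining terms form $E$.
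\end{proof}

Now we prove Theorem \ref{thm:main}.

\begin{proof}
Choose an admissible reduced word of $w$ by Lemma \ref{lem:word}. In \eqref{eq:xi} all exponents are nonnegative, so $\xi_w$ is positive by \eqref{eq:A} and Proposition \ref{prop:delta}. The other assertions are in Proposition \ref{prop:iso}.
\end{proof}

\begin{corollary}\label{cor:closed}
For $w\in W^0$, the class $\delta_0^{-1}\OO_w$ is a positive combination of the $[X_v]$ with $v\leq w$.
\end{corollary}

\begin{proof}
This is clear for $w=\id$. Otherwise every reduced word of $w$ ends with the letter $0$. Take an admissible one. Since $f_\ell=1$, the operator $\delta_0^{-1}$ cancels the leftmost operator in \eqref{eq:O}, and the remaining exponents are nonnegative. The class involves only the $\iota_v$ with $v\leq w$, hence only the $[X_v]$ with $v\leq w$.
\end{proof}

\section{Schubert Classes of the Affine Grassmannian}

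\subsection{Compatibility with the Pontryagin product}

The $T$-fixed points of $Gr$ are the lattices $t^\beta V_0$, where $\beta\in\ZZ^n$ has sum zero. In both theories, $\pi_*$ sends $\iota_w$ to the class of the fixed point $\pi(w)$. By \eqref{eq:AD}, $\pi_*A_i=0$ for $i\not\equiv0$. So $\pi_*$ kills $[X_w]$ and $\xi_w$ if $w\notin W^0$. For $w\in W^0$ it sends $[X_w]$, $\xi_w$, and $\OO_w$ to the corresponding classes of $Gr$, which we denote by the same symbols. Consequently $K_*^T(Gr)=R\cdot H_*^T(Gr)$, and $\theta$ induces an isomorphism
\begin{equation}\label{eq:thetaGr}
\theta:K_*(Gr)\overset{\sim}{\longrightarrow}H_*(Gr),\qquad
\xi_w\mapsto\sum_{v\in W^0}c_{w,v}(1,\dots,1)\,[X_v].
\end{equation}

In both theories, the equivariant Pontryagin product of the fixed points $t^\beta V_0$ and $t^\gamma V_0$ is the fixed point $t^{\beta+\gamma}V_0$ (see \cite{Lam,LSS,LLMiS}). The two products therefore agree, and \eqref{eq:thetaGr} is an isomorphism of rings.

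\subsection{Identification with symmetric functions}

Let $\lambda\mapsto w_\lambda$ be the usual bijection $\mathcal B_k\to W^0$. The partition $(r)$ corresponds to $\rho_r=s_{r-1}\cdots s_1s_0$. The theorems of \cite{Lam} and \cite{LSS} give ring isomorphisms
\begin{equation}\label{eq:sym}
H_*(Gr)\simeq\Lambda_{(n)},\ \ [X_{w_\lambda}]\mapsto s^{(k)}_\lambda,\qquad
K_*(Gr)\simeq\Lambda_{(n)},\ \ \xi_{w_\lambda}\mapsto g^{(k)}_\lambda,
\end{equation}
and $s^{(k)}_{(r)}=g^{(k)}_{(r)}=h_r$ for $1\leq r\leq k$.

\begin{lemma}\label{lem:sym}
Under \eqref{eq:sym}, the map $\theta$ is the identity of $\Lambda_{(n)}$, and $\delta_0$ induces $\sigma$.
\end{lemma}

\begin{proof}
For $r\leq k$, all the exponents $e_p$ of the word $(r-1,\dots,1,0)$ are zero. By \eqref{eq:xi}, $\theta(\xi_{\rho_r})=[X_{\rho_r}]$. Thus the ring homomorphism $\theta$ fixes the generators $h_1,\dots,h_k$.

The operator $\delta_0$ descends to $Gr$, where it multiplies the fixed point $t^\beta V_0$ by $Y_1^{\beta_1}\cdots Y_n^{\beta_n}$. So it is a ring automorphism. Up to a monomial, $\delta_i^{-1}$ is the cap product with the total equivariant Chern class of $L_i/V_{i-M}$. At $Y_a=1$, therefore, $\delta_i$ is the cap product with $c(L_i/V_{i-M})^{-1}$. For $r\leq k$, the Schubert variety of $\rho_r$ in $Gr$ is
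\[
\{L_0\mid V_{-1}\subset L_0\subset V_r\}=\PP^r,
\]
and $L_0/V_{-1}=\OO(-1)$ on it. Hence $\delta_0[\PP^r]=\sum_{j\leq r}[\PP^j]$, that is, $\delta_0(h_r)=\sigma(h_r)$.
\end{proof}

Now we prove Theorem \ref{thm:Gr} and Corollary \ref{cor:quantum}.

\begin{proof}
By Lemma \ref{lem:sym} and \eqref{eq:thetaGr},
\[
g^{(k)}_\lambda=\sum_{\mu\leq\lambda}c_{w_\lambda,w_\mu}(1,\dots,1)\,s^{(k)}_\mu ,
\]
and the coefficients are nonnegative by Theorem \ref{thm:main}. By \eqref{eq:words} and Lemma \ref{lem:sym}, $\tilde g^{(k)}_\lambda$ is the specialization of $\pi_*\delta_0^{-1}\OO_{w_\lambda}$. So it is $k$-Schur positive by Corollary \ref{cor:closed}.

For Corollary \ref{cor:quantum}, compose $\theta$ with the two Peterson maps. For $w\in W^0$, the class $\theta(\OO_w)$ is the sum of the $\theta(\xi_v)$ over $v\leq w$ in $W^0$. Each summand is $[X_v]$ plus a nonnegative combination of lower classes, which gives the displayed formula. Finally, $\OO^u=Q^\beta\OO^u/Q^\beta$ and $Q_i=Q^{\beta+\alpha_i^\vee}/Q^\beta$. The formula applies to these numerators and denominators when $\beta$ is sufficiently antidominant.
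\end{proof}

\section{A Combinatorial Rule}

\subsection{The equivariant strong Pieri rule}

The Hall pairing with $h_r$ is a functional on $\Lambda_{(n)}=H_*(Gr)$, and so defines a class $h_r\in H^{2r}(Gr)$ for every $r\geq0$. It is the Schubert class of $\rho_r$. We use the following form of the Pieri rule for $\FF$; see also \cite{BSS}.

\begin{theorem}[Lee \cite{Lee}]\label{thm:Lee}
In $H_*(\FF)$ we have $\pi^*h_r\cap[X_w]=\sum_S[X_{v(S)}]$, where $S$ runs over the strong $0$-strips with top $w$ that consist of $r$ covers.
\end{theorem}

\begin{proposition}\label{prop:exact}
In \eqref{eq:delta} we have $E=0$.
\end{proposition}

\begin{proof}
After shifting all indices, we may assume $i=0$. At $Y_a=1$, the operator $\delta_0$ is the cap product with a class pulled back from $Gr$. By Lemma \ref{lem:sym}, the value of this class on $f\in\Lambda_{(n)}$ is the constant term of $\sigma(f)$, which is $f(1,0,0,\dots)=\sum_r\langle h_r,f\rangle$. So the class is $\sum_rh_r$. Theorem \ref{thm:Lee} now shows that $E$ vanishes at $Y_a=1$. As $E$ is positive, it is zero.
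\end{proof}

\subsection{Walks}

Let $(i_1,\dots,i_\ell)$ be a word, and let $\mathbf d=(d_1,\dots,d_\ell)$ be a sequence of nonnegative integers. A {\it $\mathbf d$-walk\/} starts at $\id$ and has $\ell$ stages. At stage $r$ it first goes up from its current element $u$ to $us_{i_r}$, which is required to be greater than $u$. It then goes down along $d_r$ successive strong $i_r$-strips, any of which may be empty. The weight of the walk is the product of the weights of all its strips, including the empty ones.

\begin{theorem}\label{thm:rule}
Let $(i_1,\dots,i_\ell)$ be an admissible reduced word of $w$. Then
\[
c_{w,v}=Y_{i_1}\cdots Y_{i_\ell}\sum_P\wt(P),
\]
where $P$ runs over the $(e_1,\dots,e_\ell)$-walks ending at $v$. If $w=w_\lambda\neq\id$, we have the following.

(1) The coefficient of $s^{(k)}_\mu$ in $g^{(k)}_\lambda$ is the number of $(e_1,\dots,e_\ell)$-walks ending at $w_\mu$.

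(2) The coefficient of $s^{(k)}_\mu$ in $\tilde g^{(k)}_\lambda$ is the number of $(f_1,\dots,f_{\ell-1},0)$-walks ending at $w_\mu$.
\end{theorem}

\begin{proof}
Expand \eqref{eq:xi} and \eqref{eq:O} by means of \eqref{eq:A} and Propositions \ref{prop:delta} and \ref{prop:exact}. Then apply $\pi_*$ and Lemma \ref{lem:sym}.
\end{proof}

\subsection{Examples}

We write $[23]$ for $[X_{s_2s_3}]$, and so on.

\begin{example}
Let $n=2$ and $w=s_1s_0$, so that $(e_1,e_2)=(1,0)$. There are two strong $1$-strips with top $s_1$. The empty one has weight $Y_1/Y_2$, and $\id\lessdot s_1$ has weight $1/Y_2$. Hence
\[
\xi_{s_1s_0}=Y_1^2\,[10]+Y_1\,[0],\qquad g^{(1)}_{1,1}=h_1^2+h_1 .
\]
\end{example}

\begin{example}
Let $n=4$ and $\lambda=(2,1,1)$, and set all $Y_a=1$. The word $(2,3,1,0)$ of $w_\lambda$ has exponents $(e_r)=(1,1,0,0)$ and $(f_r)=(0,1,0,1)$. We have
\[
\delta_2[2]=[2]+[\id],\qquad \delta_3[3]=[3]+[\id],\qquad \delta_3[23]=[23]+[2]+[3].
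\]
The chain $\id\lessdot s_3\lessdot s_2s_3$ does not contribute, because its marks are $4,3$. Therefore
\begin{align*}
g^{(3)}_{2,1,1}&=s^{(3)}_{2,1,1}+s^{(3)}_{3}+2s^{(3)}_{2,1}+s^{(3)}_{2},\\
\tilde g^{(3)}_{2,1,1}&=s^{(3)}_{2,1,1}+s^{(3)}_{3}+s^{(3)}_{2,1}.
\end{align*}
The word $(3,1,0)$ gives $g^{(3)}_{2,1}=s^{(3)}_{2,1}+s^{(3)}_2$. So $\tilde g^{(3)}_{2,1,1}=g^{(3)}_{2,1,1}-g^{(3)}_{2,1}$, which is the numerator displayed in \cite[\S1.9]{IIM}.
\end{example}

\section{Discussion of Other Groups}

Let $G$ be a simple, simply connected complex group. We keep the notation $W^0$, $[X_w]$, and $\OO_w$ for its affine Grassmannian $Gr_G$. The substitution \eqref{eq:subst} is special to $GL_n$, and we replace it by the Riemann--Roch map $\tau$. Let $\mathcal L$ be the ample generator of the Picard group of $Gr_G$.

\begin{proposition}\label{prop:G}
For every integer $m$, the map $\tau_m(\alpha)=\tau(\alpha\otimes\mathcal L^m)$ is a ring isomorphism $K_*(Gr_G)_\QQ\to H_*(Gr_G)_\QQ$. There is an $m_0$, depending only on $G$, such that $\tau_m(\OO_w)$ is a nonnegative combination of Schubert classes for all $m\geq m_0$ and all $w\in W^0$.
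\end{proposition}

\begin{proof}
The equivariant Riemann--Roch map \cite{EG} preserves the classes of fixed points, and the weight of $\mathcal L$ at the fixed point $t^\beta$ is linear in $\beta$. As in Section 4, it follows that $\tau_m$ is multiplicative. Moreover,
\[
\tau_m(\OO_w)=\exp(m\,c_1(\mathcal L))\cap\bigl([X_w]+\text{a combination of the $[X_v]$ with $v<w$}\bigr),
\]
so $\tau_m$ is bijective. For $v\leq w$, the coefficient of $[X_v]$ is a polynomial in $m$ of degree $\ell(w)-\ell(v)$, whose leading coefficient is positive by the Chevalley formula. Thus each single class $\tau_m(\OO_w)$ is nonnegative for large $m$.

We have $\OO_{wt_\beta}=\OO_w\,\OO_{t_\beta}$ for $w\in W^0$ and antidominant $\beta$ \cite{Kato,LLMiS}. By Gordan's lemma, the antidominant translations form a finitely generated monoid, and $W^0$ is generated under this monoid by finitely many elements. So every $\OO_w$ is a product of classes from one finite list. Choose $m_0$ for that list. Since the structure constants of $H_*(Gr_G)$ are nonnegative \cite{LS}, the same $m_0$ works for all $w$.
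\end{proof}

We do not know an explicit value of $m_0$, or whether an integral statement like Theorem \ref{thm:Gr} holds outside type $A$.

\end{document}
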